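\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SB}{SB}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{The symbol length of algebras of index $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime different from the characteristic. We prove that, after an extension of degree prime to $p$, every central simple algebra of index $p^2$ and exponent $p$ is similar to a product of $p$ symbol algebras of degree $p$, and that the number $p$ is optimal. Without the assumption on the exponent, one symbol of degree $p^2$ and $p-1$ symbols of degree $p$ suffice, given enough roots of unity. For $\Z_3\times\Z_3$ crossed products no extension is needed, so Matzri's bound of $31$ symbols in exponent $3$ drops to the optimal value $3$. We also prove the lower bound $p^{r-e}$ for the symbol length in index $p^r$ and exponent $p^e$.
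\end{abstract}

\maketitle

\section{Introduction}

Let $F$ contain a primitive $n$-th root of unity $\rho_n$. An \emph{$n$-symbol} is the Brauer class $(a,b)_n$ of the algebra with generators $i,j$ and relations $i^n=a$, $j^n=b$, $ji=\rho_nij$, where $a,b\in F^\times$. We write Brauer groups additively. By the Merkurjev--Suslin theorem, every class killed by $n$ is a sum of $n$-symbols. The symbol length problem asks how many are needed; see \cite[\S3]{ABGV}.

\subsection*{Previous results}
To my knowledge, the best previous results are the following. Roots of unity are assumed where needed.

\begin{itemize}
\item For $p=2$, a class of index $4$ and exponent $2$ is a sum of two $2$-symbols (Albert \cite{Al}). Any class of index $4$ is the sum of a $4$-symbol and a $2$-symbol (Lorenz--Reichstein--Rowen--Saltman \cite{LRRS}).

\item For $p=3$, the bounds are those of Matzri \cite{Ma1}, listed in the table below.

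\item For $p\ge5$, the explicit upper bounds in index $p^2$ are exponential in $p^2$. Matzri \cite{Ma2} proved that $e(p^{m-1}-1)$ symbols suffice in exponent $p^e$ over a $C_m$ field. Combined with Merkurjev's computation of essential $p$-dimension \cite{Me}, this gives $p^{p^2+p-1}-1$ symbols in exponent $p$ and $2(p^{p^2}-1)$ symbols in exponent $p^2$. These bounds hold after a prime-to-$p$ extension, over fields containing an algebraically closed field.

\item For odd $p$, there are classes of index $p^2$ and exponent $p$ that need at least three symbols (Tignol \cite{Ti2}, Karpenko \cite{Ka}). In index $p^r$ and exponent $p$ the lower bounds are linear in $r$ (Jacob \cite{Ja}).

\item A cyclic algebra of degree $p^r$ and exponent $p^e$ needs at most $p^{r-e}$ symbols of degree $p^e$ (Tignol \cite{Ti1}).
\end{itemize}

\subsection*{New results}

\begin{mthm}\label{A}
Let $\operatorname{char}F\ne p$, and let $A$ be a central simple $F$-algebra of index dividing $p^2$.
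\begin{enumerate}
\item[(a)] If $p[A]=0$, then over some finite extension of degree prime to $p$, the class $[A]$ is a sum of $p$ symbols of degree $p$.
\item[(b)] If $\rho_{p^2}\in F$, then over some finite extension of degree prime to $p$, the class $[A]$ is a sum of one symbol of degree $p^2$ and $p-1$ symbols of degree $p$.
\end{enumerate}
\end{mthm}

\begin{mthm}\label{B}
Let $A_0$ be a central division algebra of degree and exponent $p^r$ over any field $k$, and let $1\le e\le r$. Let $F$ be the function field of the Severi--Brauer variety of the division algebra of class $p^e[A_0]$, and put $A=A_0\otimes_kF$. Suppose that $F'/F$ is a finite extension of degree prime to $p$, and that $[A_{F'}]=[D_1]+\dots+[D_m]$ for central simple $F'$-algebras $D_i$. Then
\[
\sum_{i=1}^m(\deg D_i-1)\ \ge\ p^r-p^{r-e}.
\]
The class $[A_{F'}]$ has index $p^r$ and exponent $p^e$, and it is not a sum of fewer than $p^{r-e}$ classes of algebras of degree $p^e$.
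\end{mthm}

Taking $r=2$ and $e=1$, we conclude that \emph{up to prime-to-$p$ extensions, the symbol length in index $p^2$ and exponent $p$ is exactly $p$}. Taking $A_0=(\alpha,\beta)_{p^r}$ over $\mathbb C(\alpha,\beta)$ shows that Tignol's bound $p^{r-e}$ for cyclic algebras is sharp for all $p,r,e$.

Theorem \ref{A}(b) also shows that the Brauer class of an algebra of degree $p^2$ has essential $p$-dimension at most $2p$ over a base field containing $\rho_{p^2}$, since $p$ symbols have $2p$ entries. This was known for $p=2,3$ \cite{LRRS,Ma1}. For $p\ge 5$ it improves the bound $p^2+1$ given by \cite{Me}.

For $p=3$ we obtain bounds over the ground field itself.

\begin{mthm}\label{C}
Let $\rho_3\in F$, and let $A$ be a central simple $F$-algebra of degree $9$.
\begin{enumerate}
\item[(a)] Suppose $3[A]=0$. Then $[A]$ is a sum of $200$ symbols of degree $3$. If $A$ contains a cyclic cubic extension of $F$, three symbols suffice.
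\item[(b)] Suppose $\rho_9\in F$. Then $[A]$ is a sum of $560$ symbols of degree $9$ and $840$ of degree $3$. If $A$ contains a cyclic cubic extension of $F$, one symbol of degree $9$ and two of degree $3$ suffice.
\end{enumerate}
\end{mthm}

\begin{center}
\begin{tabular}{l|r|r}
 & Matzri \cite{Ma1} & Theorem \ref{C}\\ \hline
$\Z_3\times\Z_3$ crossed product of exponent $3$ & $31$ & $3$\\
any $\Z_3\times\Z_3$ crossed product & $4$ & $3$\\
degree $9$, exponent $3$ & $277760$ & $200$\\
degree $9$ & $35840$ & $1400$
\end{tabular}
\end{center}

The first line is optimal. Indeed, for $A_0=(\alpha,\beta)_9$ and $e=1$, the algebra of Theorem \ref{B} has the maximal subfield $F(\sqrt[3]\alpha,\sqrt[3]\beta)$. We do not claim that the other three lines, or Theorem \ref{A}(b), are optimal.

\subsection*{Methods and credit}
The device of adding one symbol in order to make one trace vanish comes from \cite{LRRS} and \cite{Ma1}. The construction of $\Z_p\times\Z_p$ subfields after a prime-to-$p$ extension is due to Rowen and Saltman \cite{RS}. We iterate these two steps on a tower of $\PP^1$-bundles and solve up to $p-1$ equations at once by intersection theory modulo $p$. This use of a tower is inspired by Rost's proof of the chain lemma \cite{HW}. In exponent $p$ we do not make coefficients of a characteristic polynomial vanish. Instead we match them with those of an element of a fixed cyclic subfield.

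The lower bound follows Karpenko's approach \cite{Ka} through the topological filtration on $K_0$ of Severi--Brauer varieties. It uses Euler characteristics of subvarieties of bounded dimension, as in \cite{ELW}. The Merkurjev--Suslin theorem is not used in the proofs.

\section{Preliminaries}

In this section $k$ is a field containing $\rho=\rho_p$. We choose $\rho_{p^2}$, when it is present, so that $\rho_{p^2}^p=\rho$. Then $p(a,b)_{p^2}=(a,b)_p$. Zero counts as a symbol, and multiples of symbols are symbols.

We use the following standard facts \cite{Al,GS}.
\begin{itemize}
\item A class split by a Kummer extension $k(\sqrt[n]a)$ of degree $n$ has the form $(a,b)_n$. This symbol vanishes if and only if $b$ is a norm from that extension.
\item If $L$ is a subfield of a central simple algebra $B$, then $[B_L]$ is the class of the centralizer of $L$.
\item If $\rho_3\in k$, every class of index dividing $3$ is a $3$-symbol (Wedderburn).
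\item If $\rho_n\in k$, the corestriction of an $n$-symbol along a separable extension of degree $d$ is a sum of $d$ symbols of degree $n$ (Rosset--Tate, \cite[7.4.11]{GS}).
\end{itemize}

A \emph{skew pair} in a central simple $k$-algebra is a pair of invertible elements $(t,v)$ with $t^p\in k$ and $vt=\rho tv$.

\begin{lem}\label{skew}
Let $(t,v)$ be a skew pair in a division algebra $B$ of degree $p^2$ over $k$. Put $a=t^p$, $K=k(t)$ and $y=v^p$.
\begin{enumerate}
\item The reduced characteristic polynomial of $v$ is $f(T^p)$, where $f(Y)=Y^p+c_1Y^{p-1}+\dots+c_p$ and $c_p=(-1)^p\Nrd v$.
\item If $y\in k$, then $[B]-(a,y)_p$ has index dividing $p$.
\item If $y\notin k$, then $L=k(y)$ has degree $p$, the minimal polynomial of $y$ is $f$, and $[B_L]=(a,y)_p$.
\item If $p[B]=0$, then $\Nrd v\in\N_{K/k}(K^\times)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $v$ is conjugate to $\rho v$. In (2), the elements $t,v$ generate a symbol algebra of degree $p$, whose centralizer has degree $p$.

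In (3), $y$ commutes with $t$ and $v$ does not. Hence $k\subsetneq L\subsetneq k(v)$, and $[L:k]=p$. The centralizer of $L$ has degree $p$ over $L$, so it is the symbol algebra generated by $t$ and $v$.

For (4), if $y\in k$ then $\Nrd v=y^p=\N_{K/k}(y)$. Otherwise
\[
0=p[B]=\cores_{L/k}(a,y)_p=(a,\N_{L/k}y)_p=(a,\Nrd v)_p.\qedhere
\]
\end{proof}

Let $B$ be a central simple $k$-algebra, and let $s\in B$ generate a field of degree $p$, with $s^p\in k$. Then $B$ is graded by the subspaces $B_i=\{b: bs=\rho^isb\}$, $i\in\Z/p$. For $\mu\in k^\times$ put $R=k[\lambda]/(\lambda^p-\mu)$, and define the \emph{twist}
\[
B^\mu=\bigoplus_{i\in\Z/p}B_i\lambda^i\ \subset\ B\otimes_kR .
\]

\begin{lem}\label{twist}
The $k$-algebra $B^\mu$ is central simple of the same degree as $B$. Its reduced norm and trace are the restrictions of those of $B\otimes R$. The class $[B^\mu]-[B]$ is a $p$-symbol.
\end{lem}

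\begin{proof}
Since $\lambda$ is invertible, multiplication gives an isomorphism $B^\mu\otimes R\to B\otimes R$. This proves the first two statements. The centralizer of $s$ is $B_0$ in both algebras, so $k(s)$ splits $[B^\mu]-[B]$.
\end{proof}

\section{Index $p^2$: proof of Theorem \ref{A}}

Replace $F$ by the fixed field of a Sylow pro-$p$ subgroup of $\operatorname{Aut}(\overline F/F)$. This field is a union of finite extensions of degree prime to $p$, and any identity between Brauer classes over it holds over one of them. So throughout this section we assume that \emph{every finite extension of $F$ has $p$-power degree}.

It follows that $\rho\in F$ and that every nontrivial finite extension contains a cyclic subextension of degree $p$. In particular, every class of index $p$ is a $p$-symbol. Also, any zero-cycle of degree prime to $p$ has an $F$-point in its support.

We may assume that $A$ is a division algebra of degree $p^2$. Consider the condition
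\begin{equation}\tag{H}
\ind([A]+\sigma)\ge p^2\quad\text{whenever $\sigma$ is a sum of $p-1$ symbols of degree $p$.}
\end{equation}
If (H) fails, then $[A]$ is a sum of $p$ symbols of degree $p$, and both parts of the theorem hold. \emph{We therefore assume} (H). We shall reach a contradiction in case (a), and the required decomposition in case (b).

\subsection{Laurent fields}
A \emph{Laurent field} is a field $\Phi=F((x_1))\cdots((x_d))$ with $d\ge0$. It has a henselian valuation $w$ with residue field $F$ and lexicographically ordered value group $\Z^d$, given on monomials by
\[
w(x_1^{e_1}\cdots x_d^{e_d})=(e_d,\dots,e_1).
\]
We put $w(0)=\infty$. The valuation extends uniquely to $\overline\Phi$. It also extends to every central division $\Phi$-algebra $B$, by $w(b)=w(\Nrd b)/\deg B$ \cite[Ch.~1]{TW}. All roots of the reduced characteristic polynomial of $b$ have value $w(b)$.

A \emph{$1$-unit} is an element $\varepsilon$ with $w(\varepsilon-1)>0$. By Hensel's lemma, a $1$-unit in a finite extension of $\Phi$ is a $p^2$-th power in that extension.

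\begin{lem}\label{laurent}
Let $\Phi$ be a Laurent field. Then \textup{(H)} holds for $A_\Phi$, with symbols over $\Phi$. If $\rho_{p^2}\in F$ and $[A_\Phi]$ is a sum of one $p^2$-symbol and $p-1$ symbols of degree $p$, then so is $[A]$.
\end{lem}

\begin{proof}
Let $\Phi'=F((x_1^{1/p^2}))\cdots((x_d^{1/p^2}))$. Every element of $\Phi^\times$ is the product of a constant, a monomial and a $1$-unit, so it lies in $F^\times(\Phi'^\times)^{p^2}$. Thus each symbol in question agrees over $\Phi'$ with a symbol defined over $F$. The map $\Br F\to\Br\Phi'$ preserves the index, because $D((x))$ is a division ring whenever $D$ is. In particular it is injective. Both assertions follow.
\end{proof}

\subsection{Geometric conventions}
In this section a \emph{variety} is a smooth projective integral $F$-scheme. Let $x$ be an $F$-point of a variety $X$. An ordered regular system of parameters at $x$ gives inclusions $\OO_{X,x}\subset F[[x_1,\dots,x_d]]\subset\Phi$. We call the resulting map $F(X)\to\Phi$ an \emph{embedding at $x$}. Units of $\OO_{X,x}$ have value $0$, and non-units have positive value.

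An \emph{alteration} will mean a surjective generically finite morphism of degree prime to $p$ whose source is a variety. We use Gabber's theorem \cite[Thm.~2.1]{IT} in the following form.

\begin{quote}
For an integral projective $F$-scheme $X$ and a closed subset $Z\subsetneq X$, there is an alteration $X'\to X$ such that the preimage of $Z$ is a strict normal crossings (snc) divisor.
\end{quote}

The prime-to-$p$ extension of the ground field allowed in that theorem is trivial for our $F$. By first normalizing, we can also arrange that $F(X')$ contains a given extension of $F(X)$ of degree prime to $p$.

Suppose that, near an $F$-point $x$, the divisor of $g\in F(X)^\times$ is supported on an snc divisor. Then $g$ is a unit times a Laurent monomial in suitable parameters at $x$. Placing each parameter last in turn gives
\begin{equation}\label{reg}
w(g)\ge0\text{ for all embeddings at }x\quad\Longrightarrow\quad g\in\OO_{X,x}.
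\end{equation}

A divisor $D$ on $X$ is a \emph{root divisor} of $g\in F(X)^\times$ if the support of $\dv(g)-pD$ has no $F$-point. Equivalently, $g/\pi^p$ is a unit at every $F$-point, where $\pi$ is a local equation of $D$ at that point. Root divisors pull back along surjective morphisms of varieties. The sum of root divisors of two functions is a root divisor of their product.

\subsection{A tower of twists}
A maximal subfield of $A$ contains a cyclic subfield $F(t)$ of degree $p$, with $t^p=a\in F^\times$. Fix this $a$.

\begin{defn}
Let $0\le d\le p-1$. A \emph{$d$-family} $(X,B,t,v,D)$ consists of:
\begin{itemize}
\item a variety $X$ of dimension $d$;
\item a central simple $F(X)$-algebra $B$ of degree $p^2$ such that $[B]-[A_{F(X)}]$ is a sum of $d$ symbols of degree $p$;
\item a skew pair $(t,v)$ in $B$ with $t^p=a$;
\item a root divisor $D$ of $\Nrd v$ whose self-intersection number $(D^d)$ is prime to $p$.
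\end{itemize}
\end{defn}

The pullback of a $d$-family along an alteration is again a $d$-family. The last condition gives $X$ an $F$-point, so $F(X)$ embeds over $F$ into a Laurent field. By Lemma \ref{laurent}, condition (H) holds over $F(X)$. Moreover $B$ is a division algebra, and it remains one under every $F$-embedding of $F(X)$ into a Laurent field.

\begin{prop}\label{tower}
There is a $d$-family for every $0\le d\le p-1$.
\end{prop}

\begin{proof}
For $d=0$ take $X=\operatorname{Spec}F$, $B=A$ and $D=0$, with $v$ given by the Skolem--Noether theorem. Here $(D^0)=\deg X=1$.

Now let $(X,B,t,v,D)$ be a $d$-family with $d\le p-2$. We keep the same notation after each alteration.

\smallskip
\emph{Step 1: a second cyclic subfield.}
By Lemma \ref{skew}(2) and (H), the element $y=v^p$ is not central. So $L=F(X)(y)$ has degree $p$. Its Galois group embeds in $S_p$, so $L$ becomes cyclic over the fixed field of a Sylow $p$-subgroup. After an alteration, we thus have $L=F(X)(s)$ with $s^p\in F(X)$.

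The element $s$ commutes with $t$ and $v$. Also $t\notin L$, since $t$ does not commute with $v$. Hence $E=F(X)(s,t)$ is a maximal subfield of $B$ with Galois group $\Z_p\times\Z_p$. Choose $z\in B^\times$ with
\[
zt=tz,\qquad zs=\rho sz .
\]
Then $z^p$ centralizes $E$ and commutes with $z$, so $z^p\in F(X)(t)$.

\smallskip
\emph{Step 2: a root divisor of $\Nrd z$.}
After another alteration, we may assume that a single snc divisor supports the divisors of all nonzero coefficients of the reduced characteristic polynomials of $z,z^2,\dots,z^{p-1}$.

Consider an embedding into $\Phi$ at an $F$-point. The extension $\Phi(t)/\Phi$ is unramified, because $a\in F^\times\setminus F^{\times p}$. Therefore
\[
w(\Nrd z)=p\,w(z^p)\in p\Z^d .
\]
So every component of $\dv(\Nrd z)$ that contains an $F$-point has multiplicity divisible by $p$. Keep only these components and divide their multiplicities by $p$. The result is a root divisor $\Delta$ of $\Nrd z$.

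\smallskip
\emph{Step 3: choosing a power of $z$.}
Consider the polynomial
\[
P(T)=\sum_{j=1}^{d+1}\binom{d+1}{j}\,(D^{d+1-j}\Delta^{j-1})\,T^{j-1}\ \in\ \mathbb F_p[T].
\]
It has degree at most $d\le p-2$, and its constant term $(d+1)(D^d)$ is nonzero. So $P(l)\neq0$ for some $l\in\{1,\dots,p-1\}$. Replace $z,\Delta,s$ by $z^l,l\Delta,s^{l'}$, where $ll'\equiv1\pmod p$. We still have $zt=tz$ and $zs=\rho sz$, and $\Delta$ is still a root divisor of $\Nrd z$. In addition,
\begin{equation}\label{nonzero}
\sum_{j=1}^{d+1}\binom{d+1}{j}(D^{d+1-j}\Delta^{j-1})\not\equiv0\pmod p .
\end{equation}

\smallskip
\emph{Step 4: the new family.}
Let $\mu$ be an indeterminate. Let $q\colon X'\to X$ be the $\PP^1$-bundle with function field $F(X)(\mu)$ whose fibre coordinate is $m=\mu\pi$ over an open set on which $\Delta$ has equation $\pi$. Let $S$ and $S_0$ be the disjoint sections $m=\infty$ and $m=0$. Then
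\begin{equation}\label{divmu}
\dv(\mu)=S_0-S-q^*\Delta .
\end{equation}
Using the twist with respect to $s$, put
\[
B'=(B_{F(X')})^\mu,\qquad v'=(1+\lambda z)v,\qquad D'=q^*D-S .
\]
We have $t,v,\lambda z\in B'$ and $v't=\rho tv'$. By Lemma \ref{twist}, the class $[B']-[A_{F(X')}]$ is a sum of $d+1$ symbols of degree $p$.

\smallskip
\emph{Step 5: $D'$ is a root divisor of $\Nrd v'$.}
Since $z$ is conjugate to $\rho z$, we have
\[
\Nrd(1+\lambda z)=\sum_{j=0}^pn_j\mu^j,\qquad n_0=1,\quad n_p=\Nrd z,
\]
where $n_j$ is the elementary symmetric function of degree $pj$ in the roots of the reduced characteristic polynomial of $z$. In particular $v'$ is invertible. It suffices to show that $-S$ is a root divisor of this function.

Let $x\in X(F)$, and let $\pi$ be a local equation of $\Delta$ at $x$. For every embedding at $x$ we have $w(n_j)\ge pj\,w(z)=j\,w(\pi)$. By \eqref{reg},
\[
\Nrd(1+\lambda z)=G(m),\qquad G(m)=\sum_{j=0}^p\frac{n_j}{\pi^j}\,m^j\in\OO_{X,x}[m].
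\]
The leading coefficient of $G$ is a unit. So $G(m)/m^p$ is a unit at the point $m=\infty$ over $x$, as required there. Also $G(0)=1$. It remains to show that $G(m_0)$ is a unit of $\OO_{X,x}$ for each $m_0\in F^\times$.

Suppose it is not. Choose an embedding into $\Phi$ at $x$, and put $\mu_0=m_0/\pi\in\Phi^\times$. The class of the twist $(B_\Phi)^{\mu_0}$ differs from $[A_\Phi]$ by $d+1\le p-1$ symbols. By Lemma \ref{laurent} this twist is a division algebra. In it, $1+\lambda z$ has reduced norm $G(m_0)$, and hence has positive value. So do its conjugates $1+\rho^i\lambda z$ under the powers of $s$. But these $p$ elements add up to $p$, which has value $0$. This is a contradiction.

\smallskip
\emph{Step 6: the intersection number.}
From \eqref{divmu} and $S\cdot S_0=0$ we get $S^2=-S\cdot q^*\Delta$. Hence $(-S)^j=-S\cdot(q^*\Delta)^{j-1}$ for $j\ge1$. Since $(q^*D)^{d+1}=0$, it follows that
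\[
(D'^{\,d+1})=-\sum_{j=1}^{d+1}\binom{d+1}{j}(D^{d+1-j}\Delta^{j-1}).
\]
This is prime to $p$ by \eqref{nonzero}. So $(X',B',t,v',D')$ is a $(d+1)$-family.
\end{proof}

\subsection{Solving $d$ equations in a $d$-family}
Fix a $d$-family and put $y=v^p$. Say that $g\in F(X)$ has \emph{weight $j$} if $w(g)\ge j\,w(y)$ for every $F$-embedding of $F(X)$ into a Laurent field. For example, the coefficient $c_j$ in Lemma \ref{skew}(1) has weight $j$, because all roots of $f$ have value $w(y)$.

\begin{lem}\label{solve}
Let $g_j\in F(X)$ have weight $j$ for $1\le j\le d$. Then there is an $F$-embedding of $F(X)$ into a Laurent field such that $w(g_j)>j\,w(y)$ for all $1\le j\le d$.
\end{lem}

\begin{proof}
Weights are preserved by alterations. So we may assume that $D$ and the divisors of the nonzero $g_j$ are supported on one snc divisor. Let $\pi$ be a local equation of $D$ at an $F$-point $x$. For every embedding at $x$ we have $w(\pi)=w(\Nrd v)/p=w(y)$. By \eqref{reg}, $g_j/\pi^j\in\OO_{X,x}$.

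Let $Z_j$ be the support of $\dv(g_j)-jD$ if $g_j\neq0$, and let $Z_j=X$ if $g_j=0$. The product of the $d$ divisor classes $-jD$ is represented by a zero-cycle on $\bigcap_jZ_j$ \cite[\S\S2.3--2.5]{Fu}. Its degree is $(-1)^d\,d!\,(D^d)$, which is prime to $p$ because $d\le p-1$. So $\bigcap_jZ_j$ has an $F$-point $x$. Each $g_j/\pi^j$ lies in the maximal ideal at this point, and any embedding at $x$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{A}(a)}
Take a $(p-2)$-family. Let $y$ and $f$ be as in Lemma \ref{skew}, and put $K=F(X)(t)$. Since $p[B]=0$, there is $\delta\in K$ with $\N_{K/F(X)}\delta=\Nrd v$. Its Galois conjugates are $\delta_i=v^i\delta v^{-i}$ for $0\le i<p$. Put $h(Y)=\prod_i(Y-\delta_i)$. The monic polynomials $h$ and $f$ have the same constant term, so
\[
h(Y)-f(Y)=\sum_{j=1}^{p-1}g_jY^{p-j},\qquad g_j\in F(X).
\]
Under every $F$-embedding into a Laurent field, $w(\delta_i)=w(\Nrd v)/p=w(y)$. Thus $g_j$ has weight $j$. By Lemma \ref{solve}, we may choose an embedding into $\Phi$ with $w(g_j)>j\,w(y)$ for all $j\le p-2$. In the subfield $\Phi(t,y)$ of the division algebra $B_\Phi$ we have
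\begin{equation}\label{key}
\prod_{i=0}^{p-1}(y-\delta_i)=h(y)=\sum_{j=1}^{p-1}g_jy^{p-j}.
\end{equation}

We claim that there is a nonzero $b\in\Phi(t,y)$ such that $(bv)^p=c\varepsilon$, where $c\in\Phi^\times$ and $\varepsilon$ is a $1$-unit of $\Phi(y)$. There are two cases.

\emph{Case 1: $w(g_{p-1})=(p-1)w(y)$.} By \eqref{key}, $h(y)=g_{p-1}y\,\varepsilon^{-1}$ for a $1$-unit $\varepsilon\in\Phi(y)$. In particular $y\ne\delta$. Take $b=(y-\delta)^{-1}$. Then
\[
(bv)^p=\Big(\prod_{i=0}^{p-1}v^ibv^{-i}\Big)v^p=h(y)^{-1}y=g_{p-1}^{-1}\,\varepsilon .
\]

\emph{Case 2: $w(g_{p-1})>(p-1)w(y)$.} Now the product in \eqref{key} has value greater than $p\,w(y)$. Its $p$ factors are conjugate under powers of $v$, so each has value greater than $w(y)$. The same is then true of their sum $py-\Tr\delta$. Hence $y$ is $(\Tr\delta)/p$ times a $1$-unit, and we take $b=1$.

This proves the claim. Write $\varepsilon=\eta^p$ with $\eta\in\Phi(y)$. The element $\eta$ commutes with $t$, $v$ and $b$. So $(t,\eta^{-1}bv)$ is a skew pair with $(\eta^{-1}bv)^p=c$. By Lemma \ref{skew}(2), the class $[B_\Phi]-(a,c)_p$ has index at most $p$. But it differs from $[A_\Phi]$ by $p-1$ symbols of degree $p$, contradicting Lemma \ref{laurent}. Thus (H) fails, and $[A]$ is a sum of $p$ symbols of degree $p$. \qed

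\subsection{Proof of Theorem \ref{A}(b)}
Take a $(p-1)$-family, and apply Lemma \ref{solve} to the coefficients $c_1,\dots,c_{p-1}$ of $f$. This gives an embedding into $\Phi$ with $w(c_j)>j\,w(y)$ for all $j<p$. Choose $\theta\in\overline\Phi$ with $\theta^{p^2}=-c_p$. Then $w(\theta^p)=w(y)$. Hence the polynomial
\[
\theta^{-p^2}f(\theta^pT^p)=T^{p^2}+\sum_{j=1}^{p-1}c_j\theta^{-pj}\,T^{p(p-j)}-1
\]
has integral coefficients and reduces to $T^{p^2}-1$.

By Hensel's lemma, the reduced characteristic polynomial of $v$ has a simple root in $\Phi(\theta)$. The corresponding idempotent has reduced rank one, so $\Phi(\theta)$ splits $B_\Phi$. As $B_\Phi$ is a division algebra, $\Phi(\theta)/\Phi$ is a Kummer extension of degree $p^2$. Therefore $[B_\Phi]$ is a $p^2$-symbol.

So $[A_\Phi]$ is a sum of one $p^2$-symbol and $p-1$ symbols of degree $p$. By Lemma \ref{laurent}, so is $[A]$. \qed

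\section{The lower bound: proof of Theorem \ref{B}}

Put $n=p^r$, $q=p^e$ and $N=n/q$. Let $C$ be the division algebra of class $q[A_0]$. Its exponent is $N$. Multiplying a nonzero $p$-primary class by $p$ lowers its index by a factor of at least $p$ \cite{Al}, so $\deg C=N$. Put $X=\SB(A_0)$ and $Z=\SB(C)$. Then $\dim X=n-1$, $\dim Z=N-1$ and $F=k(Z)$.

Over $\bar k$ we have
\[
K_0(\PP^{n-1}\times\PP^{N-1})=\Z[x,y]/\big((x-1)^n,(y-1)^N\big),
\]
where $x=[\OO(-1,0)]$ and $y=[\OO(0,-1)]$. By Quillen's theorem \cite[\S8, Thm.~4.1]{Qu}, applied to each factor, the image of $K_0(X\times Z)$ in this ring is spanned by the elements
\begin{equation}\label{quillen}
\ind\big((i+qj)[A_0]\big)\,x^iy^j,\qquad 0\le i<n,\quad 0\le j<N .
\end{equation}

\begin{lem}\label{euler}
If $W\subset X_F$ is an integral closed subscheme with $\dim W<n-N$, then $p$ divides $\chi(W,\OO_W)$.
\end{lem}

\begin{proof}
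The closure $\mathcal W$ of $W$ in $X\times Z$ has codimension $n-1-\dim W\ge N$. Let $\xi$ be the image of $[\OO_{\mathcal W}]$ in
\[
R=\mathbb F_p[x,y]/\big((x-1)^n,(y-1)^N\big)=\mathbb F_p[x,y]/(x^n-1,\ y^N-1).
\]
The Chow groups of a product of projective spaces are generated by products of linear subspaces. So the filtration of its $K_0$ by codimension of support is the filtration by powers of the ideal $(x-1,y-1)$. Hence $\xi\in(x-1,y-1)^N$.

An element in \eqref{quillen} vanishes in $R$ unless $n$ divides $i+qj$, and in that case it equals $(x^{-q}y)^j$. Therefore
\[
\xi=\sum_{j=0}^{N-1}a_j(x^{-q}y)^j,\qquad a_j\in\mathbb F_p .
\]
Set $x=1$. Since $\xi\in(x-1,y-1)^N$, we get $\sum a_jy^j=0$ in $\mathbb F_p[y]/(y-1)^N$. So all $a_j$ vanish, and $\xi=0$.

Now restrict to the generic fibre of the projection to $\PP^{N-1}_{\bar k}$. We find that $[\OO_W]$ becomes divisible by $p$ after extending scalars from $F$ to $\bar k(Z)$. The Euler characteristic is additive and is unchanged by field extension. The lemma follows.
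\end{proof}

Suppose now that $[A_{F'}]=\sum[D_i]$. Let $Y=\prod\SB(D_i)$, a smooth projective $F'$-variety. Then
\[
\dim Y=\sum(\deg D_i-1),\qquad\chi(Y,\OO_Y)=1 .
\]
Each $[D_i]$ vanishes in $\Br(Y)$, and hence so does $[A_{F'}]$. Therefore $X_{F'}\times Y\to Y$ is the projective bundle of a vector bundle of rank $n$. Let $\OO(-1)$ be its tautological line bundle, and put
\[
\kappa=(1-[\OO(-1)])^{n-1}\in K_0(X_{F'}\times Y).
\]
For a line bundle $\mathcal L$, multiplication by $1-[\mathcal L]$ lowers the filtration by dimension of support by one step. So $\kappa$ is an integer combination of classes of sheaves whose supports have dimension at most $\dim Y$. All direct images of $\OO(-i)$ on $Y$ vanish for $1\le i\le n-1$. So the Euler characteristic of $\kappa$ over $F'$ is $\chi(Y,\OO_Y)=1$.

Push $\kappa$ forward along the proper map $X_{F'}\times Y\to X_F$. The result is an integer combination of classes $[\OO_W]$, with $W$ integral and $\dim W\le\dim Y$. Its Euler characteristic over $F$ is $[F':F]$, which is prime to $p$. So $\chi(W,\OO_W)$ is prime to $p$ for one of these $W$. Lemma \ref{euler} gives $\dim Y\ge n-N$, which is the asserted inequality.

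Taking $m=1$ gives $\ind A_{F'}>n-N\ge n/p$, so the index is $n$. By Amitsur's theorem \cite[5.4.1]{GS}, the kernel of $\Br k\to\Br F$ is generated by $q[A_0]$. So $A$ has exponent $q$, and so does $A_{F'}$ because $[F':F]$ is prime to $p$. Finally, if every $D_i$ has degree $q$, the inequality reads $m(q-1)\ge N(q-1)$. Thus $m\ge N=p^{r-e}$. \qed

\section{Degree $9$ over the ground field: proof of Theorem \ref{C}}

In this section $p=3$, and $F$ is any field containing $\rho=\rho_3$. A bar denotes the nontrivial automorphism of a quadratic \'etale $F$-algebra $Q$. It acts on tensor products with $Q$ through the factor $Q$.

\begin{lem}\label{cubic}
Let $L/F$ be a cubic field extension. There are a quadratic \'etale $F$-algebra $Q$ and a generator $s$ of the $Q$-algebra $L\otimes Q$ with $s^3\in Q$ and $s\bar s=1$. If $L/F$ is not cyclic, then $Q$ is a field.
\end{lem}

\begin{proof}
If $L=F(s_1)$ with $s_1^3\in F$, take $Q=F\times F$ and $s=(s_1,s_1^{-1})$. Otherwise let $Q$ be the discriminant field, and let $\sigma$ generate $\operatorname{Gal}(LQ/Q)$. Choose $s_1\neq0$ with $\sigma(s_1)=\rho s_1$. Then $\sigma(\bar s_1)=\rho^{-1}\bar s_1$, so $s=s_1/\bar s_1$ works.
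\end{proof}

\begin{lem}\label{cores}
Let $Q/F$ be a separable quadratic field extension, and let $\rho_n\in F$. If $b,d\in Q^\times$ and $b\bar b=1$, then $\cores_{Q/F}(b,d)_n$ is a single $n$-symbol.
\end{lem}

\begin{proof}
If $b\in F$, use the projection formula. Otherwise write $d=\alpha+\beta b$ with $\alpha,\beta\in F$. If $\alpha\beta=0$, then $(b,d)_n=(b,c)_n$ for some $c\in F^\times$, because $(b,-b)_n=0$. The corestriction is then $(b\bar b,c)_n=0$. If $\alpha\beta\ne0$, write $d=\alpha(1-cb)$ with $c\in F^\times$. Then $(b,d)_n=(b,\alpha)_n-(c,1-cb)_n$, whose corestriction is $-(c,\N_{Q/F}(1-cb))_n$.
\end{proof}

\subsection{Algebras with a cyclic cubic subfield}

\begin{prop}\label{three}
Let $A$ be a central simple $F$-algebra of degree $9$ containing a cubic field $K=F(t)$ with $t^3=a\in F$. Suppose that \textup{(a)} $3[A]=0$, or that \textup{(b)} $\rho_9\in F$. Then
\[
[A]=(a,c)_3+\sigma_1+\sigma_2,
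\]
where $c\in F^\times$, $\sigma_1$ is a $3$-symbol, and $\sigma_2$ is a $3$-symbol in case \textup{(a)} and a $9$-symbol in case \textup{(b)}.
\end{prop}

\begin{proof}
We may assume that $[A]$ is not a sum of two $3$-symbols. By Wedderburn's theorem, every algebra of degree $9$ whose class differs from $[A]$ by a $3$-symbol is then a division algebra.

In Steps 1 and 2 we find such an algebra $A'\supset K$, with a skew pair $(t,v)$, such that
\begin{align}
\Trd(v^3)=3\Tr_{K/F}\delta\ \text{ and }\ \Nrd v=\N_{K/F}\delta\ \text{ for some }\delta\in K&\quad\text{in case (a)},\label{ca}\\
\Trd(v^3)=0&\quad\text{in case (b)}.\label{cb}
\end{align}

\smallskip
\emph{Step 1: a family of twists.}
Choose a skew pair $(t,v_0)$ in $A$. By Lemma \ref{skew} and our assumption, $L_0=F(v_0^3)$ is a cubic field. It commutes with $t$ and does not contain $t$. Take $Q$ and $s$ for $L_0$ as in Lemma \ref{cubic}. If $Q=F\times F$, constructions over $Q$ are made in each factor.

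By Skolem--Noether there is $u\in A_Q^\times$ with $us=\rho su$ and $ut=\rho tu$. Then $\bar us=\rho^{-1}s\bar u$ and $\bar ut=\rho t\bar u$. So $z=\bar uu^{-1}$ satisfies
\[
zt=tz,\qquad zs=\rho sz,\qquad \bar z=z^{-1}.
\]
The element $x=z^3$ centralizes $Q[s,t]$ and commutes with $z$, so $x\in K_Q^\times$. Since $x\bar x=1$, Hilbert's Theorem 90 gives $x=\bar\varepsilon/\varepsilon$ with $\varepsilon\in K_Q^\times$.

Write $\N$ and $\Tr$ for the norm and trace of $K/F$ and of its scalar extensions. In the centralizer of $K_Q$, the element $z$ has reduced characteristic polynomial $T^3-x$. Hence
\begin{equation}\label{nz}
\Nrd(\alpha+\beta z)=\N(\alpha^3+\beta^3x)
\end{equation}
for $\alpha,\beta$ in any commutative $Q$-algebra. In particular $\Nrd\bar u/\Nrd u=\N\bar\varepsilon/\N\varepsilon$. So $\nu=\Nrd u/\N\varepsilon$ lies in $F^\times$.

For $c\in Q^\times$ put $\mu=\bar c/c$, and form the twist $(A_Q)^\mu$ with respect to $s$. Extend the bar by $\bar\lambda=\lambda^{-1}$. It exchanges degrees $i$ and $-i$, so it preserves the twist. By Galois descent, the fixed ring $A_c$ is a central simple $F$-algebra of degree $9$. It contains $K$ and $L_0$, and $L_0$ has the same centralizer in $A_c$ as in $A$. So $[A_c]-[A]$ is split by $L_0$, and is a $3$-symbol by Wedderburn's theorem. Thus $A_c$ is a division algebra.

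The nonzero element
\[
v_c=c\lambda u+\bar c\lambda^{-1}\bar u=(c\lambda+\bar c\lambda^{-1}z)\,u
\]
lies in $A_c$ and forms a skew pair with $t$. Put $\delta_c=c\bar c\,(c\varepsilon+\bar c\bar\varepsilon)\in K$. We have $(c\lambda)^3=c^2\bar c$, and homogeneous elements of nonzero degree have reduced trace $0$. Together with \eqref{nz}, this gives
\begin{gather*}
\Trd(v_c^3)=c\bar c\,\Tr_{Q/F}\big(c\Trd(u^3)\big),\qquad
\Tr\delta_c=c\bar c\,\Tr_{Q/F}(c\Tr\varepsilon),\\
\Nrd v_c=\N(c^2\bar c+c\bar c^2x)\Nrd u=\nu\,\N\delta_c .
\end{gather*}

\smallskip
\emph{Step 2: a linear equation.}
In case (a), Lemma \ref{skew}(4) applied to $A_1$ shows that $\nu$ is a norm from $K$. Multiplying $\varepsilon$ by an element of $K^\times$, we may assume $\nu=1$. Put $h=\Trd(u^3)-3\Tr\varepsilon\in Q$ in case (a), and $h=\Trd(u^3)$ in case (b).

If some $c\in Q^\times$ satisfies $\Tr_{Q/F}(ch)=0$, then $A'=A_c$, $v=v_c$ and $\delta=\delta_c$ satisfy \eqref{ca} or \eqref{cb}, respectively. Such a $c$ exists if $h$ is zero or invertible, because $Q$ contains an invertible element of trace zero. Otherwise $Q=F\times F$ and one component of $h$ vanishes. In that case take $A'=A$, and take for $v$ and $\delta$ the corresponding components of $u$ and $\varepsilon$.

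It remains to write $[A']$ in the form $(a,c)_3+\sigma_2$. Put $y=v^3$.

\smallskip
\emph{Step 3: case \textup{(a)}.}
If $y\in F$, apply Lemma \ref{skew}(2) and Wedderburn's theorem. Otherwise, by \eqref{ca}, the characteristic polynomial of $\delta$ over $F$ and the minimal polynomial of $y$ differ only in their linear terms. Therefore
\[
\prod_{i=0}^2(y-v^i\delta v^{-i})=\kappa y\quad\text{for some }\kappa\in F .
\]
We have $y\notin K$, because $y$ commutes with $v$ and is not in $F$. So the left side is nonzero. The element $v'=(y-\delta)^{-1}v$ forms a skew pair with $t$, and $v'^3=\kappa^{-1}\in F$. Again Lemma \ref{skew}(2) and Wedderburn's theorem finish the proof.

\smallskip
\emph{Step 4: case \textup{(b)}.}
By \eqref{cb}, $L=F(y)$ is a cubic field, and $y^3-3qy\in F$ for some $q\in F$. If $q=0$, then $F(v)$ is a Kummer extension of degree $9$, and $[A']$ is a $9$-symbol.

Suppose $q\neq0$. Choose $\alpha,\beta$ in an algebraic closure of $L$ with $\alpha+\beta=y$ and $\alpha\beta=q$. Put
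\[
r=-\alpha/\beta,\qquad b=r^3,\qquad F'=F(b).
\]
Both $\alpha^3+\beta^3=y^3-3qy$ and $\alpha^3\beta^3$ lie in $F$, so $b+b^{-1}\in F$. Thus either $F'=F$, or $F'/F$ is separable quadratic and $b$ has norm $1$. Moreover
\[
\omega:=y^2/q=(1-r)(1-r^{-1}).
\]
So $L=F(y^2)\subset F(r)$. It follows that $[F(r):F']=3$, and that $b$ is not a cube in $F'$.

Let $\gamma=2[A']-(a,q)_3$. By Lemma \ref{skew}(3), $\gamma_L=(a,\omega)_3$. The Steinberg relation gives $(r,\omega)_3=0$ over $F(r)$, so $\gamma_{F(r)}=(ar,\omega)_3$. Hence $\gamma$ is split by $F'(\sqrt[3]{ar})=F'(\sqrt[9]{a^3b})$, a Kummer extension of $F'$ of degree $9$. For some $d\in F'^\times$ we therefore have
\[
\gamma_{F'}=(a^3b,d)_9=(a,d)_3+(b,d)_9 .
\]
If $F'\ne F$, take the corestriction and apply Lemma \ref{cores}. In either case, one of $\gamma$ and $2\gamma$ is the sum of a class $(a,*)_3$ and a $9$-symbol over $F$. Since $2$ is invertible modulo $9$, the same holds for $[A']$.
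\end{proof}

\subsection{Finding a cubic subfield}
We need the following results of Rains and Sam \cite[\S\S2--3]{RaS}, which hold over any field. Let $\dim V=9$. The $\mathrm{SL}(V)$-stable vectors form a nonempty open subset of $\bigwedge^3V$. For a stable vector $u$, let $X_u\subset\PP(V^*)$ be the locus where the contraction of $u$ has rank at most $4$. Then $X_u$ is a torsor under its Albanese variety $J_u$, which is an abelian surface. The translation action of $J_u[3]$ on $X_u$ extends to $\PP(V^*)$.

\begin{lem}\label{subfield}
Let $A$ be a division algebra of degree $9$ over $F$. There is a separable extension $F_1/F$, of degree prime to $3$ and at most $280$, such that $A_{F_1}$ has a cubic subfield. If $3[A]=0$, the bound $280$ can be replaced by $40$.
\end{lem}

\begin{proof}
Let $F_s$ be a separable closure of $F$, with Galois group $\Gamma$. Recall that $A$ remains a division algebra over extensions of degree prime to $3$.

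Let $M$ be a maximal subfield of $A$. The group $\Gamma$ acts on the $280$ partitions of the nine embeddings $M\to F_s$ into three triples. Since $3\nmid280$, some orbit has size prime to $3$. Let $F_1$ be the fixed field of the stabilizer of a partition in this orbit. Then the field $M\otimes F_1$ has a cubic subfield.

Now suppose $3[A]=0$. The class of $A$ in $H^1(F,\mathrm{PGL}_9)$ lifts to $H^1(F,\mathrm{GL}_9/\mu_3)$, because the obstruction is $3[A]$. Twisting $\bigwedge^3V$ by a lift gives an $F$-vector space. Since $F$ is infinite, this space contains a stable vector $u$. The construction of $X_u$ is equivariant, so $X_u$ descends to a subvariety of the twisted form of $\PP(V^*)$.

This twisted form is the Severi--Brauer variety of a division algebra, namely $A$ or its opposite. It has no proper twisted linear subvariety, so $X_u$ spans $\PP(V^*)$ over $F_s$. As $X_u$ is irreducible, each translation by a $3$-torsion point extends to $\PP(V^*)$ in only one way. We obtain a $\Gamma$-stable subgroup
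\[
(\Z/3)^4\cong J_u[3](F_s)\ \subset\ (A\otimes F_s)^\times/F_s^\times .
\]
It has $40$ subgroups of order $3$. So one of them is Galois stable over an extension $F_1$ of degree prime to $3$ and at most $40$.

Let $g\in(A\otimes F_s)^\times$ lift a generator of this subgroup. Then $F_s[g]$ is a Galois stable commutative subalgebra of dimension $2$ or $3$. It descends to a subfield of the division algebra $A_{F_1}$. The degree of this subfield divides $9$, so it is $3$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
The statements about algebras with a cyclic cubic subfield follow from Proposition \ref{three}. For the others we may assume, by Wedderburn's theorem, that $A$ is a division algebra.

Suppose first that $A$ has a non-cyclic cubic subfield. By Lemma \ref{cubic}, there is a separable quadratic extension $Q/F$ such that $A_Q$ contains a cubic field $Q(\sqrt[3]a)$ with $a\bar a=1$. Proposition \ref{three} gives $[A_Q]=(a,c)_3+\sigma_1+\sigma_2$. Take the corestriction. The first term gives one symbol, by Lemma \ref{cores}. Each of the other two terms gives two symbols, by Rosset--Tate.

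Since $2$ is invertible modulo $9$, we conclude the following for every $A$ with a cubic subfield. In case (a), $[A]$ is a sum of five $3$-symbols. In case (b), it is a sum of three $3$-symbols and two $9$-symbols.

In general, apply this conclusion over the field $F_1$ of Lemma \ref{subfield}. Take the corestriction to $F$, and multiply by the inverse of $[F_1:F]$ modulo $9$. By Rosset--Tate, case (a) needs at most $40\cdot5=200$ symbols of degree $3$. Case (b) needs at most $280\cdot3=840$ symbols of degree $3$ and $280\cdot2=560$ of degree $9$. \qed

\end{document}
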